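\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\newcommand{\C}{\mathbb C}\newcommand{\R}{\mathbb R}\newcommand{\N}{\mathbb N}
\newcommand{\K}{\mathbb K}\newcommand{\G}{\mathbb G}
\newcommand{\U}{\mathcal U}\newcommand{\PP}{\mathcal P}
\newcommand{\bdl}{\boldsymbol\delta}
\newcommand{\acl}{\operatorname{acl}^0}
\newcommand{\cb}{\operatorname{cb}}\newcommand{\tp}{\operatorname{tp}}
\newcommand{\ind}{\mathrel{\perp\!\!\!\perp}}
\newcommand{\nind}{\mathrel{\not\!\perp\!\!\!\perp}}

\title{Elekes-Szabó for varieties in weak general position}
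\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We classify the algebraic relations which satisfy the Elekes-Szabó condition for sets in weak general position, in every dimension and arity. Up to finite correspondences, they are the graphs of triangular polynomial operations. The main step is to show that a non-expanding family of correspondences acts on its orbits through nilpotent algebraic groups. We deduce an Elekes-Szabó theorem with no general position hypothesis.
\end{abstract}
\maketitle

\section{Introduction}

Elekes and Szabó \cite{ES} proved that a ternary algebraic relation over $\C$ which contains almost quadratically many triples from products of finite sets must come from an algebraic group, provided that the sets meet proper subvarieties in boundedly many points. The group is then commutative \cite{BW}. Bays and Breuillard \cite{BB} extended the classification to all arities, and to \emph{coarse general position}, where the intersections may have subpolynomial size. In dimension greater than one, these hypotheses exclude even grids. Bays, Dobrowolski and Zou \cite{BDZ} introduced \emph{weak general position}, which asks only for a power saving in the intersections. They showed that the graph of a connected algebraic group satisfies the Elekes-Szabó condition in weak general position exactly when the group is nilpotent.

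For relations not already known to come from a group, Bays and Zou proposed in \cite[Question~7.5]{BZ} that nilpotent group actions are responsible. This was confirmed for collinearity on cubic surfaces with smooth components \cite{BDZ2}, for families of correspondences acting on a set in coarse general position \cite{BZ}, and for polynomial automorphisms of the plane \cite{BZ2}. Here we treat arbitrary relations, and determine exactly which ones occur.

\begin{definition}[\cite{BDZ}]
A finite subset $A$ of a variety $W$ is in {\bf weak $(\alpha,\tau)$-general position} if $|A|\ge\alpha$ and each proper irreducible subvariety of complexity at most $\alpha$ contains at most $|A|^{1-1/\tau}$ points of $A$.
\end{definition}

\begin{definition}
Let $m\ge2$, let $S$ be a connected commutative algebraic group, and let $X=\G_a^n\times S$ have positive dimension. Write its points as $x=(x_1,\dots,x_{n+1})$, with $x_{n+1}\in S$. An operation $F:X^m\to X$ is {\bf triangular} if
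\[F(x^1,\dots,x^m)_l=x^1_l+\dots+x^m_l+p_l(x^1_{<l},\dots,x^m_{<l})\qquad(1\le l\le n+1),\]
where $p_1,\dots,p_n$ are polynomials and $p_{n+1}$ is a morphism to $S$.

An irreducible variety $V\subseteq W_0\times\dots\times W_m$ is {\bf special} if it is in co-ordinatewise correspondence with the graph of such an $F$. This means that, over some algebraically closed field of definition, $V$ and the graph $x^0=F(x^1,\dots,x^m)$ have generic points $(a_i)$ and $(x^i)$ with each $a_i$ interalgebraic with $x^i$.
\end{definition}

For a closed subvariety $V\subseteq W_0\times\dots\times W_m$, let $V^\circ$ be the open set of points which are isolated in their fibre under each projection forgetting one factor. Then $V^\circ$ contains $O(N^m)$ points of any product of sets of size $N$. For the graph of a group, $V^\circ=V$.

\begin{theorem}\label{t:main}
Let $m\ge2$, and let $W_0,\dots,W_m$ be irreducible complex varieties of dimension $d\ge1$. Let $V\subseteq\prod_iW_i$ be an irreducible closed subvariety of dimension $md$ which projects dominantly to each product of $m$ factors. The following are equivalent.
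\begin{enumerate}[(I)]
\item $V$ is special.
\item $V$ is \emph{wgp-coherent}: there is a sequence $(\tau_\alpha)_{\alpha\in\N}$ such that for all $\epsilon>0$ and $\beta\in\N$ there are finite sets $A_i\subseteq W_i$, in weak $(\alpha,\tau_\alpha)$-general position for every $\alpha\le\beta$, with
$|V^\circ\cap\prod_iA_i|\ge\max_i|A_i|^{m-\epsilon}$.
\end{enumerate}
When these hold, $\tau_\alpha$ can be taken independent of $\alpha$.
\end{theorem}

The main theorem of \cite{BDZ} concerns the case that $m=2$ and $V$ is the graph of a group.\footnote{In \cite[Theorem~1.2]{BDZ}, $\tau$ is printed after $\epsilon$. It must be independent of $\epsilon$, as it is in the pseudofinite formulation \cite[Theorem~2.14]{BDZ}. Otherwise, padding a progression with generic points would make every infinite group an example.} Groups do not suffice in general: the triangular operation $(x_1+y_1,\ x_2+y_2+x_1^2y_1^2)$ is not in correspondence with any group \cite[\S4]{BB}. Weak general position can always be arranged by passing to subvarieties, so we also obtain a statement about arbitrary finite sets.

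\begin{theorem}\label{t:nogp}
For all $m\ge2$, $n,\alpha\in\N$ and $\delta>0$, there are $\epsilon>0$ and $\beta\in\N$ with the following property. Let $V\subseteq(\C^n)^{m+1}$ be a closed subvariety of complexity at most $\alpha$. Let $A_i\subseteq\C^n$ have size at most $N$, where $N\ge\beta$, and suppose $|V^\circ\cap\prod_iA_i|\ge N^{m-\epsilon}$. Then $V$ has a special subvariety $V'$ of complexity at most $\beta$ with $|V'\cap V^\circ\cap\prod_iA_i|\ge N^{m-\delta}$.
\end{theorem}

For $(II)\Rightarrow(I)$, we follow \cite{ES} in composing the correspondences obtained by freezing all but two co-ordinates of $V$. The difficulty is to show that these compositions form a family of bounded dimension. The usual Szemerédi-Trotter argument fails, since two correspondences can now agree on a large set.

Our replacement is in Section~\ref{s:cubes}. We take a long composition and duplicate $j$ of its parameters, one at a time, keeping each duplicate in the same cell of a polynomial partition as the original. The parameters remain Zariski generic, but the $2^j$ outputs have total coarse dimension $O((2-c)^j)$. So the outputs are algebraically dependent. In Section~\ref{s:action}, Abel's method for functional equations turns this dependence into the required bound. The group configuration theorem then gives a group, which is nilpotent by \cite{BDZ}. This part also applies to asymmetric problems, with a limitation recorded in Question~\ref{q}. In Section~\ref{s:tri} we derive the triangular form and prove $(I)\Rightarrow(II)$.

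Polynomial partitioning is due to Guth and Katz \cite{GK}, and the use of nearby pairs is related to the proximity method of Solymosi and Zahl \cite{SZ}. The duplication is the familiar Cauchy-Schwarz construction of cubes. Tracking coarse dimension under repeated composition is an idea from \cite{BZ,BZ2}.

\subsection{Setup}
Fix a non-principal ultrafilter $\U$ on $\N$ and an infinite $\xi\in\N^\U$, and put $\K=\C^\U$. Write $\bdl(r)$ for the standard part of $\log_\xi r$, and $\bdl(X)=\bdl(|X|)$ for internal $X$.

Consider the hereditarily finite sets over $\C$, with membership, the field operations, a predicate for $\R$ and a constant for $\sqrt{-1}$. We work in the ultrapower of this structure. It is $\aleph_1$-saturated, cardinality is definable in it, and its elements include pseudofinite sets and polynomials of non-standard degree. Parameter sets are countable. We fix a \emph{base} of parameters containing $\xi$ and an algebraically closed field $k\le\K$, and omit it from the notation.

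Write $a\equiv_Cb$ for equality of types over $C$. Let $\bdl(a/C)$ be the infimum of $\bdl(X)$ over the $C$-definable sets $X\ni a$. We write $a\ind_CD$, and say \emph{independent}, if $\bdl(a/CD)=\bdl(a/C)$. We use the following without comment.

\begin{fact}[{\cite{Hr}, \cite[\S2.1]{BB}, \cite[\S2]{BDZ2}}]\leavevmode
\begin{enumerate}[(i)]
\item $\bdl(ab/C)=\bdl(a/Cb)+\bdl(b/C)$. Hence $\ind$ is symmetric and transitive when the dimensions are finite.
\item A non-empty $C$-definable set $X$ contains some $a$ with $\bdl(a/C)=\bdl(X)$. Given $a,C,D$, there is $a'\equiv_Ca$ with $a'\ind_CD$.
\item There is an internal set $X$ of realisations of $\tp(a/C)$ with $\bdl(X)=\bdl(a/C)$.
\end{enumerate}
\end{fact}

A \emph{tuple} is a finite tuple from $\K$; points of varieties are coded by tuples. We write $\acl(e)$ for the algebraic closure of $k(e)$, $\dim(a/e)$ for transcendence degree over it, $\ind^0$ for algebraic independence over $k$, and $a\sim_eb$ for $\acl(ae)=\acl(be)$. The tuple $\cb(a/e)$ generates the field of definition of the locus of $a$ over $\acl(e)$. As $\K$ has a definable linear order, every element of $\acl(e)$ is a definable function of $e$. Finally, since $k$-points are dense in varieties over $k$:
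\begin{equation}\label{e:fs}
\parbox{.85\textwidth}{if $t\ind^0a$, then any field formula over $k$ which holds of $(t,a)$ holds of $(t_0,a)$ for some $t_0$ from $k$.}
\end{equation}

\section{Cubes in weak general position}\label{s:cubes}

\subsection{Types in weak general position}
The following notions come from \cite{BDZ,BDZ2}.

\begin{definition}
An internal subset $A$ of an irreducible variety is {\bf wgp} if $\bdl(A\cap Y)<\bdl(A)<\infty$ for every proper subvariety $Y$ over $\K$. A tuple $a$ is {\bf wgp} if $\bdl(a/e)<\bdl(a)<\infty$ for every tuple $e$ with $a\nind^0e$. It has {\bf gap} $\eta>0$ if moreover $\bdl(a/e)\le\bdl(a)-\eta$ for all such $e$.
\end{definition}

\begin{remark}\label{r:sets}
Let $W$ be irreducible over $k$. If $A\subseteq W$ is wgp and defined over the base, then any $a\in A$ with $\bdl(a)=\bdl(A)$ is generic in $W$ and wgp. Conversely, let $a$ be generic in $W$ with gap $\eta$, and let $A$ be an internal set of realisations of $\tp(a)$. Then $\bdl(A\cap Y)\le\bdl(a)-\eta$ for every proper subvariety $Y$. To see this, apply the definition to a point of $A\cap Y$ of maximal $\bdl$ over $A$ and the coefficients of $Y$.
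\end{remark}

\begin{lemma}\label{l:gap}
Every wgp tuple has a gap.
\end{lemma}
\begin{proof}
Suppose $a$ is wgp with no gap, and put $I(e)=\bdl(a)-\bdl(a/e)$. Let $r<\dim a$ be least such that there are tuples $e$ with $\dim(a/e)=r$ and $I(e)$ arbitrarily small. Choose $\epsilon>0$ such that $I(e)<2\epsilon$ implies $\dim(a/e)\ge r$.

Let $I(e)<\epsilon$ and $\dim(a/e)=r$. By the choice of $\epsilon$, independent realisations of $\tp(a/e)$ are algebraically independent over $e$. So $\cb(a/e)$ is algebraic over finitely many of them, and has finite $\bdl$. Replace $e$ by $\cb(a/e)$; this does not increase $I(e)$.

Let $e'$ be another tuple obtained in this way, moved over $a$ so that $e'\ind_ae$. Then
\[I(ee')=\bdl(ee')-\bdl(ee'/a)\le I(e)+I(e')<2\epsilon,\]
so $\dim(a/ee')=r$. Thus $a$ has the same locus over $\acl(e)$ and $\acl(e')$, whence $e\in\acl(e')$ and $I(e)\le I(e')$. Since $I(e')$ can be arbitrarily small, $I(e)=0$, contradicting wgp.
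\end{proof}

\begin{lemma}\label{l:basic}
Let $E$ be a parameter set containing a tuple $e$. Let $b=(b_1,\dots,b_n)$, where each $b_i$ has gap $\eta$, $\dim b_i\le d$, and $b_i\ind Eb_{<i}$. Then:
\begin{enumerate}[(i)]
\item $b_i\ind^0eb_{<i}$ for each $i$;
\item $\dim(y/e)\le\frac d\eta\bdl(y/E)$ for every tuple $y\in\acl(eb)$;
\item every tuple $y\in\acl(b)$ is wgp with gap $\eta$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) is immediate. For (ii), compare
\[\dim(y/e)=\sum_i\big(\dim b_i-\dim(b_i/eyb_{<i})\big),\qquad
\bdl(y/E)=\sum_i\big(\bdl(b_i)-\bdl(b_i/Eyb_{<i})\big).\]
Each term of the first sum is at most $d$, and if it is non-zero then the corresponding term of the second is at least $\eta$.

For (iii), suppose $y\nind^0c$. Moving $b$ over $y$, assume $b\ind_yc$. We have $b_i\nind^0cb_{<i}$ for some $i$, so
\[\bdl(y/c)+\bdl(b/y)=\bdl(b/c)\le\bdl(b)-\eta=\bdl(y)+\bdl(b/y)-\eta.\qedhere\]
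\end{proof}

\subsection{Polynomial partitioning}
We need a partition whose efficiency does not depend on the ambient dimension. The \emph{sign vector} of a point under a list of real polynomials records whether each is negative, zero or positive there.

\begin{lemma}\label{l:part}
Let $D,L\ge1$ be integers, and let $X\subseteq\R^n$ be a non-empty finite set on which each co-ordinate takes at most $D^L$ values. Then there is a list $\PP$ of at most $1+\log_3|X|$ polynomials of degree at most $nD$, such that at least a third of the points of $X$ share their sign vector with at most $2|X|^{1-1/(7L)}$ points of $X$.
\end{lemma}
\begin{proof}
Let $Y\subseteq X$, and fix a monomial order. The standard monomials of the ideal of $Y$ form a basis for the functions on $Y$. They are closed under taking divisors, and their exponents are less than $D^L$. Writing exponents in base $D$ encodes each of them by $L$ standard monomials with exponents less than $D$. So the polynomials of degree at most $nD$ restrict to a space of dimension at least $|Y|^{1/L}$ on $Y$.

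Put $h=\lceil(|X|/2)^{1/L}\rceil$. A generic $h$-dimensional space $Q$ of such polynomials restricts injectively to each $Y\subseteq X$ with $|Y|\ge|X|/2$. So each non-zero member of $Q$ vanishes on fewer than half of the points of $X$.

Put $s=\lceil\log_3h\rceil$, and choose $P_1,\dots,P_s\in Q\setminus\{0\}$ in turn. The polynomials before $P_i$ divide $X$ into at most $3^{i-1}<h$ sign classes. By the ham sandwich theorem, we can choose $P_i$ to be positive on at most half of each class and negative on at most half of each class.

On average, a point of $X$ is a non-zero of at least $s/2$ of the $P_i$. Hence a third of the points are non-zeros of at least $s/4$ of them. The class of such a point has size at most $2^{-s/4}|X|\le h^{-1/7}|X|\le2|X|^{1-1/(7L)}$.
\end{proof}

\begin{fact}[\cite{BaBa}]\label{f:signs}
On a real algebraic set $Z\subseteq\R^n$ of dimension at most $r$, a list of $s$ polynomials of degree at most $D$ has at most $C(sD)^r$ sign vectors. Here $C$ depends only on $n$ and the degrees of the equations of $Z$.
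\end{fact}

\subsection{Duplicating parameters}

\begin{proposition}\label{p:cube}
For all $d,\kappa,\eta>0$ there is $c>0$ with the following property. Let $x,b_1,\dots,b_n$ be tuples such that each $b_i$ has gap $\eta$, $\dim b_i\le d$, and $b_i\ind xb_{<i}$. Let $y\in\acl(xb_1\dots b_n)$ have $\bdl(y)\le\kappa$. Then for each $j\le n$ there are tuples
\[e=(x,b_1^0,b_1^1,\dots,b_j^0,b_j^1),\qquad g=(b'_{j+1},\dots,b'_n),\qquad Y=(y_\omega)_{\omega\in\{0,1\}^j}\]
such that:
\begin{enumerate}[(a)]
\item $(x,b_1^{\omega_1},\dots,b_j^{\omega_j},g,y_\omega)\equiv(x,b_1,\dots,b_n,y)$ for each $\omega$;
\item the listed entries of $e$ and $g$ are algebraically independent of one another;
\item $\dim(Y/e)\le\frac{d\kappa}\eta(2-c)^j$.
\end{enumerate}
\end{proposition}
\begin{proof}
Choose an integer $L$ such that $t:=\kappa/L$ satisfies $2dt<\eta$, and put $c=1/(7L)$. By induction on $j$, we construct $e,g,Y$ satisfying (a), with the entries of $e$ algebraically independent, together with a parameter set $E$ containing $e$ such that
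\[g\ind E\qquad\text{and}\qquad\bdl(Y/E)\le\kappa(2-c)^j.\]
Lemma~\ref{l:basic} then gives (b) and (c). For $j=0$, take $E=\{x\}$.

For the inductive step, rename the old $g$ as $(b,g)$, where $b$ is its first entry. We are free to replace $(b,g,Y)$ by any realisation of its type over $E$.

\underline{Step I}: partitioning the outputs.

Let $X$ be an internal set of realisations of $\tp(Y/E)$ with $\bdl(X)=\bdl(Y/E)$. Take real and imaginary parts. The set of values of each co-ordinate on $X$ has $\bdl\le\kappa$, so Lemma~\ref{l:part} applies with $\bdl(D)\le t$. Let $\PP$ be the resulting list.

Choose $Y$ anew among the third of $X$ given by the lemma, with $\bdl(Y/EX\PP)=\bdl(X)$. Choose the corresponding $(b,g)$ independent of $X\PP$ over $EY$. Then $bg\ind_EX\PP$, so we may add $X$ and $\PP$ to $E$. The sign vector $z$ of $Y$ now satisfies
\begin{equation}\label{e:gain}
\bdl(Y/Ez)\le(1-c)\bdl(Y/E).
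\end{equation}

\underline{Step II}: finding a cell for $b$ which does not depend on $g$.

A \emph{sample} is a finite sequence $w=(g_l,z_l)_{l\le r}$ of realisations of $\tp(gz/Eb)$, independent over $Eb$. Write $\bar g=(g_l)_l$ and $\bar z=(z_l)_l$. We have $\bar g\ind_Eb$ and $\bdl(\bar z/Eb\bar g)=0$, so
\[I(w):=\bdl(b)-\bdl(b/Ew)=\bdl(\bar z/E\bar g).\]
Each $z_l$ is the sign vector of a tuple $Y_l\in\acl(ebg_l)$. The locus of $(b,Y_1,\dots,Y_r)$ over $k(e\bar g)$ has real dimension at most $2d$, and $\bdl(|\PP|)=0$. By Fact~\ref{f:signs}, $I(w)\le2dt$ for every sample, whatever its length.

Let $\theta$ be the supremum of $I$. Choose samples $w_s$ with $I(w_s)\to\theta$, independent over $Eb$, and let $w=(w_s)_{s\in\N}$. Finite concatenations of the $w_s$ are samples, so $\bdl(b/Ew)\ge\bdl(b)-2dt$.

Move $(g,Y)$ over $Eb$ to be independent of $w$. Then $g\ind_Ebw$. Appending $(g,z)$ to $w_s$ gives a sample on which $I$ has value $I(w_s)+\bdl(z/Egw_s)$. This is at most $\theta$, so letting $s\to\infty$ gives $\bdl(z/Egw)=0$. Therefore
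\begin{equation}\label{e:cost}
\bdl(b/Ewgz)=\bdl(b/Ew)>\bdl(b)-\eta.
\end{equation}

\underline{Step III}: duplicating $b$.

Take $(b',Y')\equiv_{Ewgz}(b,Y)$, independent of $b$ over $Ewgz$. By \eqref{e:cost},
\[\bdl(b'/Ewgzb)=\bdl(b'/Ew)>\bdl(b')-\eta.\]
The equality gives $b'\ind_{Ew}gb$, and hence $g\ind Ebb'$. The inequality gives $b'\ind^0eb$. Since $z$ is definable over $EY$ and $Y'\equiv_{Ez}Y$, \eqref{e:gain} gives
\[\bdl(YY'/E)\le\bdl(Y/E)+\bdl(Y'/Ez)\le(2-c)\bdl(Y/E).\]
We conclude by taking $(b_{j+1}^0,b_{j+1}^1)=(b,b')$, and replacing $Y$ by $YY'$ and $E$ by $Ebb'$.
\end{proof}

\section{Nilpotent actions from families of correspondences}\label{s:action}

In this section we prove the following. We treat several families at once because we will need a single group for all of them.

\begin{theorem}\label{t:action}
Let $m\ge1$, and let $a_0,\dots,a_m,f_1,\dots,f_m$ be tuples with $\bdl(a_0)<\infty$. Suppose that for each $i\ge1$, the tuple $f_i$ is wgp and
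\[a_0\sim_{f_i}a_i,\qquad f_i\ind a_0,\qquad f_i\ind a_i.\]
Suppose also that $\acl(a_0)\cap\acl(a_1)=k$.

Then there is a connected nilpotent algebraic group $G$ acting faithfully and transitively on a variety $X$, all over $k$, and there are generic points $a_i'\in X$ with $a_i'\sim a_i$, such that $a_i'=h_ia_0'$ for some $h_i\in G$ algebraic over $f_i$.
\end{theorem}

\subsection{Abel's method}
The next lemma is a form of the classical bound on the rank of a web; see \cite{PP} for the method.

\begin{lemma}\label{l:abel}
Let $K\le L$ be algebraically closed fields of characteristic $0$. Let $x_1,\dots,x_M$ be tuples from $L$ which are pairwise algebraically independent over $K$, each of transcendence degree at most $d$. Let $\lambda_1,\dots,\lambda_M\in L^\times$. Then the $K$-space of solutions of
\[\sum_i\lambda_iv_i=0,\qquad v_i\in K(x_i)^{\rm alg},\]
has dimension at most $M^{d+1}$.
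\end{lemma}
\begin{proof}
Let $T$ be a finite-dimensional space of solutions. Fix a transcendence basis of each $K(x_i)$, and write $\partial_i^\alpha$ for the corresponding partial derivatives on $K(x_i)^{\rm alg}$. Let $J_i^r\subseteq\operatorname{Hom}_K(T,L)$ be the $L$-span of the maps $v\mapsto\partial_i^\alpha v_i$ with $|\alpha|\le r$, and put $J^r=\sum_iJ_i^r$. A derivation $D$ of $L/K$ acts by composition. We have $DJ_i^r\subseteq J_i^{r+1}$, and $DJ_i^r\subseteq J_i^r$ if $D$ kills $x_i$.

Fix $i$ and $\alpha$ with $|\alpha|=M$, and write $\partial_i^\alpha$ as a product of $M$ first-order factors. By pairwise independence, the $l$-th factor extends to a derivation $D_l$ of $L/K$ which, if $l\ne i$, kills $x_l$. Apply $D_1\cdots D_M$ to the equation. Modulo $J^{M-1}$, the $i$-th term becomes $\lambda_i\partial_i^\alpha v_i$ and the others vanish. Hence $J^M=J^{M-1}$.

So $J^{M-1}$ is stable under all derivations. The entries of its reduced echelon basis, with respect to a basis of $T$, are therefore killed by all derivations, and lie in $K$. Since $J^{M-1}$ separates the points of $T$, it is all of $\operatorname{Hom}_K(T,L)$. Thus $\dim T\le M\binom{M-1+d}{d}\le M^{d+1}$.
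\end{proof}

\subsection{Walks}
Assume the hypotheses of Theorem~\ref{t:action}. All the $a_i$ have the same $\bdl$ and the same dimension. Fix $\kappa>\bdl(a_0)$ and, by Lemma~\ref{l:gap}, a common gap $\eta$ for the $f_i$.

Consider the star graph with centre $0$ and leaves $1,\dots,m$. A {\bf walk} is a sequence $x_0,e_1,x_1,\dots,e_n,x_n$, following a route in this graph, such that:
\begin{itemize}
\item $(x_{l-1},e_l,x_l)$ realises $\tp(a_0,f_i,a_i)$ on a step from $0$ to $i$, and $\tp(a_i,f_i,a_0)$ on a step from $i$ to $0$;
\item $x_0,e_1,\dots,e_n$ are independent.
\end{itemize}
Its \emph{parameter} is $e=(e_1,\dots,e_n)$. A \emph{loop} is a walk whose route starts and ends at $0$. A walk is \emph{transitive} if $x_0\ind^0x_n$.

The $x_l$ are interalgebraic over $e$ and have the same $\bdl$, so $x_l\ind e$ for each $l$. By Lemma~\ref{l:basic}, also $x_l\ind^0e$, and $e$ has gap $\eta$. We can prolong a walk at either end by a copy of any walk whose route fits: realise the type of the second walk independently over the common endpoint. Prolonging preserves transitivity.

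For a walk $w$, put $[w]=\cb(x_0x_n/e)$. Then $x_0\sim_{[w]}x_n$. If $w$ is a concatenation $w_1w_2$, then any two of the three correspondences determine the third up to finitely many choices. So each of $[w_1],[w_2],[w]$ is algebraic over the other two. As $[w_1]\ind^0[w_2]$, we get
\begin{equation}\label{e:mono}
\dim[w]\ge\dim[w_i],\quad\text{and if }\dim[w]=\dim[w_1]\text{ then }[w]\ind^0[w_2].
\end{equation}

\begin{lemma}
There is a transitive loop.
\end{lemma}
\begin{proof}
Walk back and forth indefinitely between $0$ and $1$. Since $x_0\ind^0_{x_n}x_{n+1}$, the sequence $\dim(x_0/x_n)$ is non-decreasing, hence eventually constant. For large $n$, then, $x_0$ has the same locus over $\acl(x_n)$ and $\acl(x_{n+1})$. This locus is defined over $\acl(x_n)\cap\acl(x_{n+1})=k$.
\end{proof}

Fix a transitive loop $v$.

\begin{proposition}\label{p:bounded}
$\dim[w]$ is bounded as $w$ ranges over walks starting at the vertex $0$.
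\end{proposition}
\begin{proof}
Let $d\geq 1$ bound the dimensions of $a_0$, of the $f_i$, and of the parameter of $v$. Take $c$ from Proposition~\ref{p:cube}, and fix $j$ with $\frac{d\kappa}\eta(2-c)^j<2^j=:M$.

Let $w$ go from $x$ to $y$, with parameter $g$. Put $K=\acl(g)$. Extend each derivation $\partial$ of $K/k$ to $\acl(gx)$ by $\partial x=0$. We claim that for each co-ordinate $y^s$ of $y$, the $K$-linear map $\partial\mapsto\partial y^s$ has rank at most $M^{d+1}$.

The claim suffices. If $\partial$ kills $y$, then applying it to coefficients preserves the ideal of $(x,y)$ over $K$, so $\partial$ kills the field of definition of that ideal. Hence $\dim[w]$ is at most $M^{d+1}$ times the length of $y$.

To prove the claim, prolong $w$ backwards by $j$ copies of $v$, with parameters $b_1,\dots,b_j$ and initial point $x_*$. Apply Proposition~\ref{p:cube} to $x_*$, to the $b_l$ followed by the entries of $g$, and to $y^s$. We obtain $e$, a copy of $g$ (which we again call $g$), and $(y_\omega)_\omega$. Let $x_\omega\in\acl(e)$ correspond to $x$ under the equality of types in (a).

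The $x_\omega$ are pairwise algebraically independent over $K$. Indeed, transitivity of the $l$-th copy of $v$ gives $x\ind^0x_*(b_i)_{i\ne l}$. If $\omega_l\ne\omega'_l$, then $b_l^{\omega_l}$ is algebraically independent of $g$ and of all other entries of $e$, and $x_{\omega'}$ is algebraic over those other entries. So $x_\omega\ind^0x_{\omega'}g$.

By (c), the $M$ elements $y_\omega$ satisfy a non-zero polynomial $P$ over $k(e)$. Take $P$ of least degree, so that the values $\lambda_\omega$ of its partial derivatives at $(y_\omega)_\omega$ are not all zero. As $g\ind^0e$, each $\partial$ extends to $\acl(ge)$ with $\partial e=0$. Then
\[\sum_\omega\lambda_\omega\,\partial y_\omega=0,\qquad\partial y_\omega\in\acl(gx_\omega).\]
Apply Lemma~\ref{l:abel} to the terms with $\lambda_\omega\ne0$. For any such $\omega$, the map $\partial\mapsto\partial y_\omega$ has rank at most $M^{d+1}$. Since $(g,x_\omega,y_\omega)\equiv(g,x,y^s)$, the claim follows.
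\end{proof}

\subsection{Finding the group}
We use Hrushovski's group configuration theorem for homogeneous spaces. Its usual statement allows an algebraically independent extension of $k$, which \eqref{e:fs} removes.

\begin{fact}[{\cite[Theorem~5.4.5]{Pi}; see also \cite[\S6]{BZ}}]\label{f:config}
Let $g_1,g_2,g_3$ be pairwise algebraically independent tuples, each algebraic over the other two. Suppose that $x\ind^0g_1g_2$, $x\ind^0y$ and $y\ind^0z$, and that
\begin{gather*}
x\sim_{g_1}y,\qquad y\sim_{g_2}z,\qquad x\sim_{g_3}z,\\
g_1\sim\cb(xy/g_1),\qquad g_2\sim\cb(yz/g_2),\qquad g_3\sim\cb(xz/g_3).
\end{gather*}
Then there is a connected algebraic group $G$ acting faithfully and transitively on a variety $X$, all over $k$, and a generic $(g,x')\in G\times X$ with $g\sim g_1$, $x'\sim x$ and $gx'\sim y$.
\end{fact}

Choose a walk $w_0$ starting at the vertex $0$ with $\dim[w_0]$ maximal. Prolonging it, we may assume that it is a transitive loop, say from $x$ to $y$. By \eqref{e:mono} and maximality, $w_0$ and a second copy following it satisfy the hypotheses of Fact~\ref{f:config}. We obtain $G$, $X$, $g\sim[w_0]$, $x'\sim x$ and $y':=gx'\sim y$. Let $\pi$ be a definable function with $y'=\pi(y)$, and put $a_0'=\pi(a_0)$.

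\begin{lemma}\label{l:chart}
For each $i\ge1$ there is $h_i\in G$, algebraic over $f_i$, such that $a_i':=h_ia_0'$ is interalgebraic with $a_i$.
\end{lemma}
\begin{proof}
Prolong $w_0$ by a step $(y,f,u)\equiv(a_0,f_i,a_i)$, and let $q$ be the tuple $[\,\cdot\,]$ of the resulting walk. Then $q\sim_fg$ and $g\ind^0f$. Since $\dim q\le\dim g$ by maximality, $q\ind^0f$. Hence $f\ind^0qx$. Note that $x',u\in\acl(qx)$.

Let $(f_*,g_*,u')$ have the same field type as $(f,g,y')$ over $\acl(qx)$, with $f_*\ind^0_{qx}f$. Then $f_*\ind^0gfx$, and
\[u'\sim_{f_*}u,\qquad g_*\in\acl(qf_*),\qquad u'=g_*x'=hy',\quad\text{where }h=g_*g^{-1}.\]
The point $y'$ is generic in $X$ over $gff_*$, so the locus of $(y',u')$ over $\acl(gff_*)$ is the graph of $h$. But $u'\in\acl(y'ff_*)$, so this locus is defined over $\acl(ff_*)$. By faithfulness, $h\in\acl(ff_*)$.

Since $f_*\ind^0yfu$, \eqref{e:fs} gives $h\in\acl(f)$ with $hy'\sim u$. We conclude by $(y,f,u)\equiv(a_0,f_i,a_i)$.
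\end{proof}

\subsection{Nilpotence}
Write $\Gamma_G$ for the graph of the group operation.

\begin{fact}[{\cite[Theorem~2.14, Remark~2.15]{BDZ}, building on \cite{BGT}}]\label{f:nilp}
Let $G$ be a connected algebraic group over $\K$. Suppose $A,B,C\subseteq G$ are internal wgp sets with the same $\bdl=\beta\in(0,\infty)$, and $\bdl(\Gamma_G\cap(A\times B\times C))=2\beta$. Then $G$ is nilpotent.
\end{fact}

\begin{proof}[Proof of Theorem~\ref{t:action}]
It remains to show that $G$ is nilpotent, and we may assume that $r:=\dim G>0$. Each $a_i'$ is a definable function of $a_i$, and each $h_i$ of $f_i$. So a loop $w$ from $x$ to $y$ with parameter $e$ determines a product $h_w\in G$, algebraic over $e$, with $\pi(y)=h_w\pi(x)$. By faithfulness $h_w\sim[w]$, so $h_{w_0}$ is generic in $G$. By Lemma~\ref{l:basic}(iii), every $h_w$ has gap $\eta$.

We first bound $\bdl(h_w)$. Prolong $w$ backwards by $v$, with parameter $b$ and initial point $x_*$. Take independent realisations $(b^s,x^s,y^s)_{s\le r}$ of $\tp(b,x,y/x_*e)$. As $v$ is transitive, the $\pi(x^s)$ are algebraically independent generic points of $X$. Their common stabiliser is finite, since by faithfulness each new generic point lowers the dimension of an infinite stabiliser. So $h_w$ is algebraic over $(x^s,y^s)_{s\le r}$, and $\bdl(h_w)\le2r\kappa$.

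Put $\beta=\sup_w\bdl(h_w)$, so that $\eta\le\beta<\infty$. Given $\epsilon>0$, take a loop $w$ with $\bdl(h_w)>\beta-\epsilon$. Prolonging it by $w_0$ does not decrease $\bdl(h_w)$, so we may assume that $h_w$ is generic. Follow $w$ by a copy $w'$. The entries of $(h_{w'},h_w,h_{ww'})\in\Gamma_G$ are generic, have gap $\eta$, and have $\bdl\le\beta$. The triple has $\bdl>2\beta-2\epsilon$.

Take an internal set of realisations of its type with the same $\bdl$, and let $A,B,C$ be the projections. These have $\bdl\le\beta$, and by Remark~\ref{r:sets} they meet proper subvarieties in sets with $\bdl\le\beta-\eta$. Moreover $\bdl(\Gamma_G\cap(A\times B\times C))>2\beta-2\epsilon$.

These requirements, for all $\epsilon>0$, amount to countably many internal conditions on $(A,B,C)$: use rational exponents, and one bound on complexity at a time. By saturation they can be met simultaneously. Fact~\ref{f:nilp} now applies.
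\end{proof}

\begin{corollary}\label{c:asym}
Suppose $a\sim_fb$, where $\bdl(a)<\infty$, $f$ is wgp, $f\ind a$ and $f\ind b$. Then the conclusion of Theorem~\ref{t:action} holds for $(a_0,f_1,a_1)=(a,f,b)$, with $k$ replaced by $k'=\acl(a)\cap\acl(b)$.
\end{corollary}
\begin{proof}
Since $f\ind k'$, the hypotheses persist when $k'$ is added to the base.
\end{proof}

This imposes no general position on $a$, and no comparison between $\bdl(a)$ and $\bdl(f)$. The field $k'$ consists of the first integrals of the family. When $k'\ne k$, the corollary gives a nilpotent group on each generic orbit, but we do not show that these come from a single group over $k$. In that case it falls short of the conclusion obtained for polynomial automorphisms in \cite{BZ2}. In Theorems~\ref{t:main} and~\ref{t:nogp} we always have $k'=k$.

\begin{question}\label{q}
If $a$ is also wgp, can one always use a single nilpotent algebraic group over $k$, acting possibly intransitively? For instance, one would have to rule out the family $(x,y)\mapsto(x,\ y+1/(x-t))$, with parameter $t$.
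\end{question}

\section{Triangular operations}\label{s:tri}

For a connected commutative algebraic group $S$, let $S_u$ be its maximal vector subgroup. The quotient $S/S_u$ is semiabelian, so every morphism from an affine space to $S$ takes values in a coset of $S_u$.

\subsection{Homogeneous spaces of nilpotent groups}
In this subsection, $G$ is a connected nilpotent algebraic group acting faithfully and transitively on a variety $X$ of positive dimension, all over $k$.

\begin{lemma}\label{l:coords}
There is a connected commutative group $S$ and an isomorphism of varieties $X\cong\G_a^n\times S$, over $k$, in which each $g\in G$ acts by
\[(gx)_l=x_l+p_{g,l}(x_{<l})\qquad(1\le l\le n+1),\]
where the $p_{g,l}$ are morphisms over $k(g)$.
\end{lemma}
\begin{proof}
Let $S$ be the centre of $G$, and let $H$ be the stabiliser of a point $o\in X(k)$. Then $S\cap H=1$. The group $G/S\cong\operatorname{Ad}(G)$ is unipotent, so there is a subnormal chain $G=G_0\ge\dots\ge G_n=SH$ with successive quotients $\G_a$.

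Each map $G_{l-1}\to\G_a$ has a homomorphic section $u_l$. Indeed, by Chevalley's theorem and the Jordan decomposition, some unipotent element of the affine part of $G_{l-1}$ has non-zero image, and it generates a dense subgroup of a copy of $\G_a$. Hence
\[(x_1,\dots,x_n,s)\mapsto u_1(x_1)\cdots u_n(x_n)s\cdot o\]
is an isomorphism $\G_a^n\times S\to X$. In particular, $S$ is connected.

Put $g_0=g$. Recursively, let $p_{g,l}$ be the image of $g_{l-1}\in G_{l-1}$ in $\G_a$, and define $g_l\in G_l$ by $g_{l-1}u_l(x_l)=u_l(x_l+p_{g,l})g_l$. Then $g_l$ is a regular function of $(g,x_1,\dots,x_l)$. Finally, let $p_{g,n+1}$ be the $S$-component of $g_n\in S\times H$.
\end{proof}

\begin{lemma}\label{l:tri}
Let $m\ge2$, and let $x^1,\dots,x^m$ be algebraically independent generic points of $X$. Suppose that $x^0=h_ix^i$ for each $i\ge1$, where $h_i\in G$ is algebraic over $f_i:=(x^{i'})_{i'\ne0,i}$. Then, in the co-ordinates of Lemma~\ref{l:coords}, $x^0=F(x^1,\dots,x^m)$ for a triangular operation $F$ over $k$.
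\end{lemma}
\begin{proof}
Put $q_l=x^0_l-\sum_{i\ge1}x^i_l$. For each $i$, Lemma~\ref{l:coords} shows that $q_l$ is the value at $x^i_{<l}$ of a morphism defined over $\acl(f_i)$.

Let $l\le n$. Form a transcendence basis of $k(x^1,\dots,x^m)$ from the affine co-ordinates of the $x^i$ and bases of the fields $k(x^i_{n+1})$. For each $i$, the element $q_l$ is killed by high powers of the partial derivatives in the variables $x^i_{<l}$, and by the partial derivatives in the other variables belonging to $x^i$. An algebraic function killed by all partial derivatives of some order is a polynomial: the last non-zero derivatives lie in $k$, so we can subtract a polynomial and induct. Thus $q_l\in k[x^1_{<l},\dots,x^m_{<l}]$.

The image of $q_{n+1}$ in $S/S_u$ is algebraic over every $f_i$, so it is a $k$-point. After subtracting a point of $S(k)$, we have $q_{n+1}\in S_u$, and the same argument applies to its linear co-ordinates.
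\end{proof}

\subsection{Coherent points}
Say that $(a_0,\dots,a_m)$ is {\bf coherent} if each $a_i$ is wgp and algebraic over the others, $\bdl(a_i)>0$, and any $m$ of the $a_i$ are independent. The $a_i$ then have the same $\bdl$. Coherence is preserved when each $a_i$ is replaced by an interalgebraic tuple.

\begin{proposition}\label{p:special}
For $m\ge2$, the locus over $k$ of a coherent tuple is special.
\end{proposition}
\begin{proof}
Put $f_i=(a_{i'})_{i'\ne0,i}$. By Lemmas~\ref{l:gap} and~\ref{l:basic}, each $f_i$ is wgp and any $m$ of the $a_i$ are algebraically independent. In particular $\acl(a_0)\cap\acl(a_1)=k$. Apply Theorem~\ref{t:action}, and then Lemma~\ref{l:tri} to the points $a_i'$.
\end{proof}

For the converse, we use progressions of growing rank with generic generators, as in \cite[\S7]{BB}.

\begin{proposition}\label{p:converse}
Let $F$ be a triangular operation over $\K$. Over a suitable base, which may be taken to contain any given countable set, the graph of $F$ has a coherent generic point.
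\end{proposition}
\begin{proof}
Identify $S_u$ with $\G_a^u$, and write $p_{n+1}=s_0+q$ with $q$ a polynomial map to $S_u$. Let $c$ list the coefficients of $p_1,\dots,p_n,q$, and let $\Delta\ge1$ bound their degrees. Put $e_1=1$ and $e_{l+1}=\Delta e_l+1$. Let $\Lambda_l$ be the set of values at $c$ of the polynomials of degree at most $e_l$ with non-standard integer coefficients bounded by $\xi^{e_l}$.

Then $1\le\bdl(\Lambda_l)<\infty$, and the $(m+1)$-fold sumset of $\Lambda_l$ is covered by boundedly many translates of $\Lambda_l$. On arguments from $\Lambda_1\cup\dots\cup\Lambda_{l-1}$, the polynomial $p_l$ takes values in $\Lambda_l$. Likewise $q$ takes values in $\Lambda_{n+1}^u$.

If $S$ is trivial, put $P=\{0\}$. Otherwise, let $\nu\in\N^\U$ be greatest with $\nu^\nu\le\xi$. In each co-ordinate of the ultrapower, choose independent generic points $\gamma_1,\dots,\gamma_\nu$ of $S$ over a finitely generated field of definition of all the data. Put
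\[P=\Big\{\sum_in_i\gamma_i:0\le n_i<\nu\Big\}.\]
Then $\bdl(P)=1$, and the $m$-fold sumset of $P$ has size at most $m^\nu|P|$, so also has $\bdl=1$. By genericity, $|\Lambda_{n+1}^u+P|=|\Lambda_{n+1}^u||P|$.

The set $P$ is wgp in $S$. Indeed, points of $P$ with linearly independent coefficient vectors are independent generics. So a proper subvariety defined by $\alpha$ parameters contains at most $\alpha$ such points. It therefore contains at most $\nu^\alpha$ points of $P$, and $\bdl(\nu)=0$.

Add all these data to the base, and put $A=\Lambda_1\times\dots\times\Lambda_n\times(\Lambda_{n+1}^u+P)$. Choose independent $x_l\in\Lambda_l$, $\lambda\in\Lambda_{n+1}^u$ and $\rho\in P$, each of maximal $\bdl$. A scalar with positive finite $\bdl$ is wgp. So by Lemmas~\ref{l:gap} and~\ref{l:basic}, $x=(x_1,\dots,x_n,\lambda+\rho)$ is wgp and generic in $X$, with $\bdl(x)=\bdl(A)$.

Let $x^1,\dots,x^m$ be independent realisations of $\tp(x)$, and put $x^0=F(x^1,\dots,x^m)$. Then $x^0$ is wgp, and the sumset bounds give $\bdl(x^0)\le\bdl(A)$. By triangularity, each $x^i$ is determined by the other $m$. Hence any $m$ of them have total $\bdl$ equal to $m\bdl(A)$, and so are independent.
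\end{proof}

\subsection{Main theorems}

\begin{proof}[Proof of Theorem~\ref{t:main}]
\underline{(II) $\Rightarrow$ (I)}:
Take ultraproducts $A_i$ of sets given by (II), with $\epsilon\to0$ and $\beta\to\infty$, and put $\xi=\max_i|A_i|$. Let $k\le\C$ be a countable algebraically closed field of definition, and add the $A_i$ to the base. Choose $a\in V^\circ\cap\prod_iA_i$ with $\bdl(a)\ge m$.

Each $a_i$ is algebraic over the others and has $\bdl(a_i)\le1$. Hence $\bdl(a_i)=1$, and any $m$ of the $a_i$ are independent. The $A_i$ are wgp, so by Remark~\ref{r:sets} each $a_i$ is wgp and generic in $W_i$. Thus $a$ is coherent and $\dim a=md$, so its locus is $V$. Apply Proposition~\ref{p:special}.

\underline{(I) $\Rightarrow$ (II)}:
By Proposition~\ref{p:converse} and the correspondence, $V$ has a coherent generic point $a$, which lies in $V^\circ$. Let $\kappa=\bdl(a_i)$, and let $\eta$ be a common gap for the $a_i$. Take an internal set of realisations of $\tp(a)$ with $\bdl=m\kappa$, and let $A_i$ be its projections.

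Then $\bdl(A_i)=\kappa$ and $\bdl(V^\circ\cap\prod_iA_i)=m\kappa$. By Remark~\ref{r:sets}, $A_i$ meets proper subvarieties of $W_i$ in sets with $\bdl\le\kappa-\eta$. \L o\'s's theorem gives (II), with every $\tau_\alpha$ equal to a fixed integer greater than $\kappa/\eta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:nogp}]
Otherwise, take an ultraproduct of counterexamples with $\epsilon\to0$ and $\beta\to\infty$, and put $\xi=N$. Work over a base containing the $A_i$, with $V$ defined over $k$. As above, there is $a\in V^\circ\cap\prod_iA_i$ such that $\bdl(a_i)=1$ and any $m$ of the $a_i$ are independent.

Among tuples $e$ with $a\ind e$, choose one minimising $\dim(a/e)$, and replace $k$ by $\acl(e)$. Now $a$ is wgp. By Lemmas~\ref{l:gap} and~\ref{l:basic}(iii), so is each $a_i$, and hence $a$ is coherent. By Proposition~\ref{p:special} its locus $V'$ is special, and $\bdl(V'\cap V^\circ\cap\prod_iA_i)\ge m$.

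That $V'$ is special is witnessed by an operation $F$ and an irreducible subvariety of the product of $V'$ with the graph of $F$. The required properties of these data pass to almost all co-ordinates of the ultraproduct. So almost all of our counterexamples contain a special subvariety of bounded complexity with at least $N^{m-\delta}$ of the points, a contradiction.
\end{proof}

\begin{remark}
Let $G$ be a non-trivial connected nilpotent algebraic group. Its left and right translations generate a connected nilpotent group acting on $G$, so Lemma~\ref{l:tri} shows that its multiplication is triangular. Proposition~\ref{p:converse} therefore gives a proof of the existence half of the main theorem of \cite{BDZ} which needs no Mordell-Lang input. It also shows that (iv)$\Rightarrow$(i) of \cite[Theorem~2.14]{BDZ} holds for groups over $\K$; compare \cite[Question~2.16]{BDZ}. The other half of their theorem is an input to our proof, as Fact~\ref{f:nilp}.
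\end{remark}

\end{document}
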